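# Kerdock codes are optimal

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for $n\ge 64$ a binary code of length $n$ and minimum distance at least $(n-\sqrt n)/2$ has at most $n^2$ words. Hence the Kerdock codes are optimal at every length $4^m$, $m\ge2$. This was previously known only up to length $1024$. We also prove that for $n\ge1024$ a spherical code in $\mathbb R^n$ with inner products at most $1/\sqrt n$ has at most $n(n+2)$ points, with equality exactly for complete systems of real mutually unbiased bases. Together with the known small cases, this shows that all Kerdock spherical codes are optimal. The proofs use weighted positive definiteness and a Bachoc–Vallentin inequality for spherical caps. They need no computer.

## 1. Introduction

Let $A(n,d)$ be the largest size of a binary code of length $n$ and minimum distance at least $d$. For $n=4^m$, $m\ge2$, Kerdock [7] constructed in 1972 a code with $n^2$ words and minimum distance $(n-\sqrt n)/2$.

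Write its words as vectors with entries $\pm1/\sqrt n$ and add the signed coordinate vectors $\pm e_i$. The result is the *Kerdock spherical code*, which has $n(n+2)$ points and maximal inner product $1/\sqrt n$ [3, 4]. It is a *complete MUB configuration*: it consists of $n/2+1$ orthonormal bases and their negatives, and vectors from different bases have inner product $\pm1/\sqrt n$.

### Previous results

- The value $A(16,6)=256$ is classical [10].
- The Kerdock spherical codes are optimal among *antipodal* codes (Levenshtein [8]; see also [3]). Hence the binary codes are optimal among codes closed under complementation.
- Without that assumption, linear programming gives asymptotic optimality ([9], [2, Example 3.25]). On the sphere, Levenshtein's bound for these parameters is $n^2+\frac12n^{3/2}+\frac32n$.
- Cohn, de Laat and Leijenhorst [5] used exact computer solutions of three-point semidefinite programs to prove that the Kerdock spherical codes are optimal for $n=16,64,256,1024$. They deduced the optimality of the binary codes of lengths $64$, $256$ and $1024$. Their Conjecture 1.4 says that three-point bounds prove the optimality of both families for all $m\ge2$.

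To my knowledge, both optimality questions were open for every $m\ge6$.

### New results

**Theorem 1.** *Let $n\ge64$. A binary code of length $n$ and minimum distance at least $(n-\sqrt n)/2$ has at most $n^2$ words. Equality holds if and only if its normalized words, together with $\pm e_1,\dots,\pm e_n$, form a complete MUB configuration.*

With the classical case $n=16$, this gives
$$A\big(2^{2m},\,2^{2m-1}-2^{m-1}\big)=2^{4m}\qquad\text{for all }m\ge2 .$$
The punctured Kerdock codes are therefore optimal too, since $A(n-1,d-1)=A(n,d)$ for even $d$. By the Gray map, the $\mathbb Z_4$-Kerdock codes of length $2^{2m-1}$ [6] are optimal for the Lee metric.

**Theorem 2.** *Let $n\ge1024$, and let $C\subset S^{n-1}$ satisfy $x\cdot y\le1/\sqrt n$ for all distinct $x,y\in C$. Then $|C|\le n(n+2)$. Equality holds if and only if $C$ is a complete MUB configuration.*

A spherical code is *optimal* if no code of the same size and dimension has a smaller maximal inner product. The equality case of Theorem 2 shows that the Kerdock spherical codes are optimal for $m\ge5$. The cases $m=2,3,4$ are in [5].

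**Corollary.** *The Kerdock spherical codes are optimal in every dimension $4^m$, $m\ge2$.*

This establishes both optimality assertions in the conjecture of [5]. I do not prove that the particular semidefinite program of [5] is sharp. Theorems 1 and 2 themselves do not depend on [5].

### Method

The linear programming method sums a positive definite kernel over a code, with equal weights on all points. Bachoc and Vallentin [1] bound codes in a cap by using kernels that are invariant only under the stabilizer of the pole. In particular, points may be weighted according to their position.

We weight each point $x$ according to how close the code comes to $-x$. This shows that points with no near-antipode are inefficient, which is enough for binary codes. On the sphere there can also be pairs $x,x'$ that are nearly, but not exactly, antipodal. We show that these are inefficient by applying a cap inequality of Bachoc–Vallentin type to the two hemispheres with poles $\pm(x+x')/|x+x'|$.

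## 2. Two global inequalities

Throughout, $n\ge16$ and
$$s=1/\sqrt n,\qquad \kappa=2(1-s^2).$$
An *$s$-code* is a nonempty finite set $C\subset S^{n-1}$ with $x\cdot y\le s$ for all distinct $x,y\in C$. For a function $\varphi$ and sets $U,V\subset C$, write
$$\varphi[U,V]=\sum_{x\in U}\sum_{y\in V}\varphi(x\cdot y).$$
Diagonal terms are included.

Call $\varphi$ *positive definite* if $\sum_{x,y}a_xa_y\varphi(x\cdot y)\ge0$ for all finitely supported real weights $a$ on $S^{n-1}$. The polynomials
$$p_1(t)=t,\qquad p_2(t)=t^2-s^2,\qquad p_3(t)=t^3-\frac{3t}{n+2}$$
are positive multiples of the Gegenbauer polynomials of $S^{n-1}$, so they are positive definite [11]. Hence so is
$$g(t)=(t+s)^2(t-s)=p_3(t)+s\,p_2(t)+c\,p_1(t),\tag{1}$$
where
$$c=\frac3{n+2}-\frac1n=\frac{2s^2(1-s^2)}{1+2s^2}.$$
Note that $g(t)\le0$ for $t\le s$, and that $g(1)=(1+s)(1-s^2)$.

We use four quartic polynomials:
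$$L(t)=(t^2-s^2)^2=(t-s)g(t),\qquad \ell(t)=(t+s)g(t),$$
$$f(t)=(t+2s)g(t),\qquad h(t)=t^4+\tfrac23st^3-s^2t^2 .$$

The first lemma is a standard rank argument; compare the analysis of extremal line sets in [3].

**Lemma 1.** *Let $C$ be an $s$-code with $L[C,C]\le\kappa|C|$. Then $|C|\le n(n+2)$. If $|C|=n(n+2)$, then $L[C,C]=\kappa|C|$. If in addition $C=-C$ and all inner products lie in $\{0,\pm s,\pm1\}$, then $C$ is a complete MUB configuration.*

*Proof.* The matrix $P=(p_2(x\cdot y))_{x,y\in C}$ is the Gram matrix of the traceless symmetric matrices $xx^{\mathsf T}-I/n$. Its rank is therefore at most $D=(n-1)(n+2)/2$. Applying Cauchy–Schwarz to its eigenvalues gives
$$L[C,C]=\operatorname{tr}P^2\ \ge\ \frac{(\operatorname{tr}P)^2}{D}=\frac{\kappa|C|^2}{n(n+2)} .$$
This proves the first two claims. When $|C|=n(n+2)$, equality holds in Cauchy–Schwarz. Every nonzero eigenvalue then equals $\operatorname{tr}P/D=2$, so $P^2=2P$.

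For the last claim, choose one vector from each antipodal pair. Let $J$ be the $0$–$1$ matrix of the relation "equal or orthogonal" on these vectors. Then
$$P=(I-J/n)\otimes\begin{pmatrix}1&1\\1&1\end{pmatrix},$$
and $P^2=2P$ becomes $J^2=nJ$. So the relation is transitive and each class has $n$ elements. The classes are the required $n/2+1$ bases. ∎

Our goal is thus the inequality $L[C,C]\le\kappa|C|$.

**Lemma 2.** *For every partition $C=X\sqcup Y$,*
$$L[C,C]\le h[X,C]+\ell[X,Y]+f[Y,Y].$$

*Proof.* Put $q=\frac13s^2p_2+\frac23s^3p_1$, which is positive definite. Expanding gives
$$h=L+\tfrac23sg+q.$$
Since $c\ge s^2/2$, equation (1) shows that $\frac13sg-\frac14q$ is also positive definite.

Apply positive definiteness to $g$ with weights $1$ on $X$ and $2$ on $Y$, to $q$ with weights $1$ on $X$ and $\frac12$ on $Y$, and to $\frac13sg-\frac14q$ on $Y$. This shows that the following three quantities are nonnegative:
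$$\tfrac23s\big(g[X,X]+4g[X,Y]+4g[Y,Y]\big),$$
$$q[X,X]+q[X,Y]+\tfrac14q[Y,Y],$$
$$\tfrac13s\,g[Y,Y]-\tfrac14q[Y,Y].$$
Add them to $L[C,C]=L[X,X]+2L[X,Y]+L[Y,Y]$. The resulting polynomials are:

- on $X\times X$: $\ L+\frac23sg+q=h$;
- on $X\times Y$: $\ 2L+\frac83sg+q=h+L+2sg=h+\ell$;
- on $Y\times Y$: $\ L+3sg=f$. ∎

### The partition

Suppose $n\ge64$, so that $s\le\frac18$. Call $x,x'\in C$ *partners* if $x\cdot x'<-\frac34$. A point has at most one partner. Indeed, two distinct partners $y,z$ of $x$ would give
$$\tfrac94<\big(x\cdot(y+z)\big)^2\le|y+z|^2\le2+2s\le\tfrac94 .$$

Let $X$ be the set of points $x\in C$ that have a partner $x'$ with $|x+x'|<2s$, and let $Y=C\setminus X$. Both sets are closed under taking partners, and $X$ is a disjoint union of partner pairs. For each such pair $\pi\subset X$, put
$$E(\pi)=h[\pi,C]+\ell[\pi,Y].$$
Lemma 2 becomes
$$L[C,C]\le\sum_{\pi\subset X}E(\pi)+f[Y,Y].\tag{2}$$
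We will show that $E(\pi)\le2\kappa$ and $f[Y,Y]\le\kappa|Y|$.

**Lemma 3.** *If $\pi=\{x,-x\}$, then $E(\pi)\le2\kappa$. Equality requires $x\cdot z\in\{0,\pm s\}$ for all $z\in C\setminus\pi$.*

*Proof.* We have $h[\pi,\pi]=2h(1)+2h(-1)=2\kappa$. For $z\in C\setminus\pi$, the number $t=x\cdot z$ lies in $[-s,s]$. Hence $\ell(\pm t)\le0$, and
$$h(t)+h(-t)=2t^2(t^2-s^2)\le0,$$
with equality only for $t\in\{0,\pm s\}$. ∎

## 3. Points with no near-antipode

Say that an $s$-code has *binary type* if it is the union of $\{\pm e_1,\dots,\pm e_n\}$ and a subset of $\{\pm s\}^n$.

**Lemma 4.** *Let $C$ be an $s$-code, and suppose that either*

*(a) $n\ge64$ and $C$ has binary type, or*

*(b) $n\ge1024$.*

*If $Y\neq\emptyset$, then $f[Y,Y]<\kappa|Y|$.*

*Proof.* **Step 1: the weights.** For $x\in Y$ with partner $x'$, put
$$r=-x\cdot x',\qquad\delta=1-r,\qquad\omega=|x+x'|=\sqrt{2\delta}.$$
Then $2s^2\le\delta<\frac14$ and $2s\le\omega<1/\sqrt2$. For $x\in Y$, define
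$$\sigma_x=\begin{cases}3/4&\text{if $x$ has no partner,}\\ 2s+\delta&\text{if $x$ has a partner, in case (a),}\\ s+\omega&\text{if $x$ has a partner, in case (b).}\end{cases}$$
Partners receive the same value. In all cases $2s\le\sigma_x\le\frac34$; in case (b) this uses $\frac1{32}+\frac1{\sqrt2}<\frac34$. We claim that
$$x\cdot y\ge-\sigma_x\quad\text{for all distinct }x,y\in Y\text{ that are not partners.}\tag{3}$$

This is clear if $x$ has no partner. Otherwise $x'\cdot y\le s$, so
$$x\cdot y\ge(x+x')\cdot y-s.$$
In case (b), (3) follows from Cauchy–Schwarz. In case (a), the vectors $\pm e_i$ lie in $X$, so $x,x',y\in\{\pm s\}^n$. If $x$ and $x'$ agree in $j$ coordinates, then $\delta=2js^2$ and $|(x+x')\cdot y|\le2js^2=\delta$. This proves (3).

**Step 2: reduction to one point.** Put $a_x=\sqrt{\sigma_x-2s}$. Since $g$ is positive definite,
$$f[Y,Y]\le\sum_{x,y\in Y}\big(x\cdot y+2s+a_xa_y\big)\,g(x\cdot y).$$
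If $x\ne y$ are not partners, then $g(x\cdot y)\le0$, while (3) gives
$$x\cdot y+2s+a_xa_y\ge x\cdot y+\min(\sigma_x,\sigma_y)\ge0.$$
Dropping these nonpositive terms gives $f[Y,Y]\le\sum_{x\in Y}\Phi_x$, where
$$\Phi_x=(1+\sigma_x)g(1)+(\sigma_x-r)g(-r).$$
The second term is omitted if $x$ has no partner. It remains to show that $\Phi_x<\kappa$.

If $x$ has no partner, then
$$\Phi_x=\tfrac74(1+s)(1-s^2)\le\tfrac{63}{32}(1-s^2)<\kappa.$$

Now suppose that $x$ has a partner, and write $\sigma=\sigma_x$. We have $\sigma\le\frac34<r\le1$ and
$$-g(-r)=(r-s)(r^2-s^2)\le r^3(1-s)(1-s^2).$$
Therefore
$$\begin{aligned}\frac{\kappa-\Phi_x}{1-s^2}&\ge2-(1+\sigma)(1+s)-(1-s)(r-\sigma)r^3\\&=(1-s)\big(1-r^4-\sigma(1-r^3)\big)-2s\sigma\\&=(1-s)\,\delta\,(R-T),\end{aligned}$$
where
$$R=(1-\sigma)(1+r+r^2)+r^3,\qquad T=\frac{2s\sigma}{(1-s)\delta}.$$

**Step 3: $R>T$.** From $r^k\ge1-k\delta$ and $r\le1$ we get
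$$R\ge4-6\delta-3\sigma,\tag{4}$$
and from $r>\frac34$ we get
$$R\ge\tfrac{37}{16}(1-\sigma)+\tfrac{27}{64}.\tag{5}$$

In case (a), we have $s\le\frac18$, $\sigma\le\frac12$ and $T=(4s^2/\delta+2s)/(1-s)$.

- If $\delta\le\frac1{16}$, then $T\le\frac{18}7$ because $\delta\ge2s^2$. By (4), $R\ge4-6s-9\delta\ge\frac{43}{16}>\frac{18}7$.
- If $\delta\ge\frac1{16}$, then $T\le\frac{10}7$. By (5), $R\ge\frac{101}{64}>\frac{10}7$.

In case (b), we have $s\le\frac1{32}$ and $\sigma\le\frac32\omega$, so $T\le\dfrac{6s}{(1-s)\omega}$.

- If $\omega\le\frac15$, then $T\le\frac{96}{31}<3.1$ because $\omega\ge2s$. By (4), $R\ge4-3\omega^2-3\omega-3s>3.18$.
- If $\omega\ge\frac15$, then $T\le\frac{30}{31}$. By (5) and $\sigma\le\frac34$, we have $R\ge1$. ∎

## 4. Proof of Theorem 1

Regard the words as vectors in $\{\pm s\}^n$. Words at Hamming distance $d$ have inner product $1-2d/n$, which is at most $s$ when $d\ge(n-\sqrt n)/2$. Adding the $2n$ vectors $\pm e_i$ therefore gives an $s$-code $C$ of binary type.

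If $x,y\in\{\pm s\}^n$ and $y\ne-x$, then $|x+y|\ge2s$. The partner of $e_i$ is $-e_i$. So every pair in $X$ is exactly antipodal. Inequality (2) and Lemmas 3 and 4(a) give
$$L[C,C]\le\kappa|X|+\kappa|Y|=\kappa|C|.$$
By Lemma 1, $|C|\le n(n+2)$. Hence the binary code has at most $n^2$ words.

Suppose it has exactly $n^2$ words. Then $L[C,C]=\kappa|C|$ by Lemma 1. Lemma 4 forces $Y=\emptyset$, so $C=-C$. Lemma 3 forces all inner products to lie in $\{0,\pm s,\pm1\}$. By Lemma 1, $C$ is a complete MUB configuration. The converse follows by counting. ∎

## 5. An inequality for hemispheres

Fix $e\in S^{n-1}$ and write $u_z=e\cdot z$. In the terminology of [1, §4.3], the three-variable polynomial
$$g(t)-c\,uv-s\,p_2(u)p_2(v)$$
is positive definite. That is, for all finitely supported real weights $a$,
$$\sum_{y,z}a_ya_z\,g(y\cdot z)\ \ge\ c\Big(\sum_za_zu_z\Big)^2+s\Big(\sum_za_zp_2(u_z)\Big)^2.\tag{6}$$

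To verify this, put $w=\sum_za_zz$ and $Q=\sum_za_z(zz^{\mathsf T}-I/n)$. By (1) and the positive definiteness of $p_3$, the left side is at least $c|w|^2+s\operatorname{tr}Q^2$. Now use $|w|^2\ge(e\cdot w)^2$ and $\operatorname{tr}Q^2\ge(e^{\mathsf T}Qe)^2$.

For an $s$-code $C$ and $\lambda\ge0$, define
$$M_\lambda(e)=\sum_{z\in C,\ u_z>0}(u_z+\lambda u_z^2)^2 .$$

**Lemma 5.** *Let $n\ge1024$, and let $C$ be an $s$-code with $|C|\le(n+1)^2$. Then for every unit vector $e$,*
$$s^2M_0(e)\le0.52\qquad\text{and}\qquad s^2M_2(e)\le0.76 .$$

*Proof.* For $z\in C$, put $a_z=u_z+\lambda u_z^2$ if $u_z>0$, and $a_z=0$ otherwise. Write $M=M_\lambda(e)=\sum a_z^2$. We may assume $M>0$.

The weights are nonnegative, and $g(y\cdot z)\le0$ for distinct $y,z\in C$. So the left side of (6) is at most $g(1)M$. By (6) and two applications of Cauchy–Schwarz,
$$\begin{aligned}M&=\sum a_zu_z+\lambda\sum a_zp_2(u_z)+\lambda s^2\sum a_z\\&\le\Big(\frac1c+\frac{\lambda^2}s\Big)^{1/2}\big(g(1)M\big)^{1/2}+\lambda s^2(n+1)M^{1/2}.\end{aligned}$$
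Multiply by $s/\sqrt M$, and use $s^2g(1)/c=(1+s)(1+2s^2)/2$ and $g(1)\le1+s$. This gives
$$s\sqrt M\le\Big(\frac{(1+s)(1+2s^2)}2+\lambda^2s(1+s)\Big)^{1/2}+\lambda s(1+s^2).$$
For $s\le\frac1{32}$ we have
$$\tfrac12(1+s)(1+2s^2)<0.52,\qquad4s(1+s)<0.13,\qquad2s(1+s^2)<0.063 .$$
Taking $\lambda=0$ gives the first bound. Taking $\lambda=2$ gives $s\sqrt M<\sqrt{0.65}+0.063<0.87$, and $0.87^2<0.76$. ∎

## 6. Nearly antipodal pairs

**Lemma 6.** *Let $n\ge1024$, and let $C$ be an $s$-code with $|C|\le(n+1)^2$. Let $\pi=\{x,x'\}\subset X$ be a partner pair with $\omega=|x+x'|>0$. Then*
$$E(\pi)\le2\kappa-0.06\,\omega^2 .$$

*Proof.* Recall that $\omega<2s$. Put $r=-x\cdot x'$ and $\delta=1-r=\omega^2/2<2s^2$.

**Terms inside the pair.** We have
$$\begin{aligned}h(-1)-h(-r)&=(1-r^4)-\tfrac23s(1-r^3)-s^2(1-r^2)\\&\ge\delta\,(4-6\delta-2s-2s^2)\\&\ge\delta\,(4-2s-14s^2)\ \ge\ 3.9\,\delta.\end{aligned}$$
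Hence
$$h[\pi,\pi]=2h(1)+2h(-r)\le2\kappa-3.9\,\omega^2.\tag{7}$$

**The other terms.** Let $z\in C\setminus\pi$, and put
$$u=x\cdot z,\qquad v=x'\cdot z,\qquad\varepsilon=u+v.$$
Then $u,v\le s$ and $|\varepsilon|\le\omega<2s$. Let $E_z$ be the contribution of $z$ to $E(\pi)$. It equals $h(u)+h(v)$, plus $\ell(u)+\ell(v)$ if $z\in Y$.

We use the polynomial identity
$$h(u)+h(v)=3s^2\varepsilon^2-\tfrac{10}3s\varepsilon^3+\varepsilon^4-\tfrac12(s-u)(s-v)\big((u-v)^2+7\varepsilon^2\big).$$
To check it, substitute $u=\mu+\alpha$ and $v=\mu-\alpha$. Both sides become
$$2(\alpha^4+6\alpha^2\mu^2+\mu^4)+\tfrac43s(\mu^3+3\alpha^2\mu)-2s^2(\alpha^2+\mu^2).$$
Since $u,v\le s$, the identity gives
$$h(u)+h(v)\le3s^2\varepsilon^2-\tfrac{10}3s\varepsilon^3+\varepsilon^4.\tag{8}$$

Take the pole $e=-(x+x')/\omega$ and write $u_z=e\cdot z$, so that $\varepsilon=-\omega u_z$.

*Case $u_z\le0$.* Here $0\le\varepsilon<2s$. Both $u$ and $v$ are at least $\varepsilon-s\ge-s$, so $\ell(u),\ell(v)\le0$. By (8),
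$$E_z\le3s^2\varepsilon^2=3s^2\omega^2u_z^2 .$$

*Case $u_z>0$.* Put $\beta=-\varepsilon=\omega u_z$. Both $u$ and $v$ are at least $-s-\beta$. At most one of them is less than $-s$, because $u+v>-2s$. Now $\ell\le0$ on $[-s,s]$, and $\ell(-s-b)=b^4+2sb^3$ is increasing for $b\ge0$. Therefore
$$\ell(u)+\ell(v)\le\beta^4+2s\beta^3.$$
By (8) and $\omega<2s$,
$$\begin{aligned}E_z&\le3s^2\beta^2+\tfrac{16}3s\beta^3+2\beta^4\\&\le s^2\omega^2\big(3u_z^2+\tfrac{32}3u_z^3+8u_z^4\big)\\&\le3s^2\omega^2(u_z+2u_z^2)^2 .\end{aligned}$$

Sum over $z$ and apply Lemma 5 to the two hemispheres:
$$\sum_{z\in C\setminus\pi}E_z\le3\omega^2\big(s^2M_0(-e)+s^2M_2(e)\big)\le3.84\,\omega^2 .$$
Adding (7) proves the lemma. ∎

## 7. Proof of Theorem 2

First suppose that $|C|\le(n+1)^2$. Inequality (2) and Lemmas 3, 4(b) and 6 give $L[C,C]\le\kappa|C|$. So $|C|\le n(n+2)$ by Lemma 1. In particular, no $s$-code has exactly $(n+1)^2=n(n+2)+1$ points. By passing to a subset, no $s$-code has more points either.

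Now suppose that $|C|=n(n+2)$. Then $L[C,C]=\kappa|C|$ by Lemma 1. Lemma 4 forces $Y=\emptyset$. Lemma 6 forces every pair to be exactly antipodal. Lemma 3 then forces all inner products to lie in $\{0,\pm s,\pm1\}$. By Lemma 1, $C$ is a complete MUB configuration. Conversely, such a configuration has $2n(n/2+1)=n(n+2)$ points. ∎
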